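\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\allowdisplaybreaks

\begin{document}

\title[Sequential and supercritical bounds for the cubic NLW]{Scattering for the Defocusing Cubic Wave Equation in Dimension Five under Sequential or Supercritical Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the energy-supercritical equation $u_{tt}-\Delta u+u^3=0$ on $\R^{1+5}$ without symmetry. Bulut proved that a solution which is bounded in $\dot H^{3/2}\times\dot H^{1/2}$ throughout its lifespan is global and scatters. We weaken this hypothesis in two ways. First, it suffices to have a bound along one sequence of times, and in any of the larger spaces $\dot B^{3/2}_{2,q}\times\dot B^{1/2}_{2,q}$, $q<\infty$. Second, for Schwartz data, it suffices to have a bound in $\dot H^s\times\dot H^{s-1}$ for some $s>5/4$, on one time interval which is long in terms of the bound and the data. This is almost a quarter of a derivative below scaling.
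\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns real-valued solutions of
\begin{align*}
\textrm{(NLW)}\quad\left\lbrace\begin{array}{rl}\partial_{tt}u-\Delta u+u^3&=0,\qquad x\in\R^5,\\
(u,\partial_tu)|_{t=0}&=(u_0,u_1)\in\HH^{3/2},
\end{array}\right.
\end{align*}
where $\HH^s=\dot H^s(\R^5)\times\dot H^{s-1}(\R^5)$. We write $\vec u=(u,u_t)$. The scaling $u\mapsto\lambda u(\lambda t,\lambda x)$ preserves the equation and the $\HH^{3/2}$ norm. The conserved {\it energy}
\begin{align*}
E(\vec u)=\int_{\R^5}\frac12|u_t|^2+\frac12|\nabla u|^2+\frac14u^4\,dx
\end{align*}
lies half a derivative below this level, so the problem is {\it energy-supercritical}.

By a {\it solution} on an interval $I$ we mean a function which obeys the Duhamel formula and has $\vec u\in C_t\HH^{3/2}$ and $u\in L^6_{t,x}$ on compact subintervals. Its maximal forward time of existence is denoted by $T_+$. Let $S(t)\vec f$ be the free wave with data $\vec f$, and let $\vec S(t)\vec f=(S(t)\vec f,\partial_tS(t)\vec f)$. We say that $u$ {\it scatters} if $T_+=\infty$, $u\in L^6_{t,x}([0,\infty)\times\R^5)$, and $\vec S(-t)\vec u(t)$ converges in $\HH^{3/2}$ as $t\to\infty$. All statements have counterparts for negative times.

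Bulut \cite{Bulut5} proved that $u$ scatters if $\vec u$ is bounded in $\HH^{3/2}$ on its maximal interval of existence. Our first result asks for a bound only along a sequence of times, in any of the critical spaces
\begin{align*}
\BB_q=\dot B^{3/2}_{2,q}\times\dot B^{1/2}_{2,q}\supset\BB_2=\HH^{3/2},\qquad 2\le q<\infty.
\end{align*}

\begin{theorem}\label{thm1}
Let $2\le q<\infty$, and let $u$ be a solution to (NLW) such that
\begin{align*}
\liminf_{t\uparrow T_+}\|\vec u(t)\|_{\BB_q}<\infty.
\end{align*}
Then $T_+=\infty$ and $u$ scatters.
\end{theorem}

Thus every solution either scatters, or has all of these norms tending to infinity as $t\uparrow T_+$. Our second result replaces the critical norm by a supercritical one.

\begin{theorem}\label{thm2}
For each $s\in(\frac54,\frac32)$ there is $\epsilon>0$ with the following property. Let $u$ be a finite energy solution to (NLW). Suppose that, for some $T\in(0,T_+)$, the initial data satisfy
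\begin{align}\label{hyp_data}
E(\vec u(0))\le\epsilon^2T,\qquad\|S(t)\vec u(0)\|_{L^2_tL^\infty_x([T/2,\infty)\times\R^5)}\le\epsilon T^{-1/2},
\end{align}
and the solution satisfies
\begin{align}\label{hyp_s}
\sup_{0\le t\le T}\|\vec u(t)\|_{\HH^s}\le\epsilon T^{\frac32-s}.
\end{align}
Then $T_+=\infty$ and $u$ scatters.
\end{theorem}

For Schwartz data of any size, \eqref{hyp_data} holds for all large $T$. This leads to the following consequence.

\begin{corollary}\label{cor}
Let $u$ be a solution to (NLW) with Schwartz data which does not scatter.
\begin{enumerate}
\item[(i)] If $\frac54<s<\frac32$ and $\|\vec u(t)\|_{\HH^s}\le M$ on $[0,T_+)$, then $T_+\le T_0+C_sM^{2/(3-2s)}$, where $T_0$ depends only on $s$ and on finitely many Schwartz seminorms of the data.
\item[(ii)] If $T_+=\infty$, then for every $s>\frac54$ and $\kappa<s-1$ we have
\begin{align*}
\sup_{0\le t\le T}\|\vec u(t)\|_{\HH^s}\ge T^\kappa\quad\textrm{for all large }T.
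\end{align*}
\end{enumerate}
\end{corollary}

In particular, a global solution with Schwartz data scatters if it is bounded in $\HH^s$ for some $s>\frac54$, or if its critical norm is $O(t^\kappa)$ for some $\kappa<\frac12$.

The study of energy-supercritical waves with bounded critical norm began with Kenig and Merle \cite{KM}, who treated radial solutions in three dimensions. Killip and Visan removed the symmetry in that dimension for smooth power nonlinearities \cite{KV3}, and treated radial solutions in higher dimensions \cite{KVrad}. The cubic equation in dimensions $d\ge5$ is the subject of Bulut's papers \cite{BulutCubic,BulutRadial,Bulut5}. Radial focusing problems were studied in \cite{DKM,DL}. In all of these works the bound is uniform in time.

The results closest to Theorem \ref{thm1} are those of Duyckaerts and Roy \cite{DR} and Duyckaerts and Yang \cite{DY}. They show that a critical norm tends to infinity for non-scattering solutions which are radial and three-dimensional. Theorem \ref{thm1} is related to \cite{Bulut5} as Seregin's theorem \cite{Seregin} for the Navier--Stokes equations is related to that of Escauriaza, Seregin and \v Sver\'ak \cite{ESS}.

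We do not decide whether (NLW) can blow up, nor do we treat $q=\infty$ in Theorem \ref{thm1} or $s\le\frac54$ in Theorem \ref{thm2}. Finite time blow-up does occur for related real defocusing equations. Shao, Wei and Zhang \cite{SWZ} proved it for large odd powers in dimensions $d\ge4$. Cadiot, Ionescu and Palasek \cite{CIP} constructed discretely self-similar blow-up for the cubic equation in dimension nine. A self-similar singularity contributes equally to all large dyadic frequencies, so that $q<\infty$ is the full range one can expect in Theorem \ref{thm1} without first excluding such singularities.

\subsection{Outline of the proofs}

We use neither concentration compactness nor the result of \cite{Bulut5}. There are three main tools.
\begin{itemize}
\item {\it A space-time bound in terms of the energy} (Proposition \ref{prop_mor}). When null hyperplanes are used as time slices, as in Dirac's front form \cite{Dirac}, (NLW) resembles a Schr\"odinger equation in four dimensions. We carry out in these variables the interaction Morawetz argument of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT1}; see also \cite{PV,TVZ}. This gives $\|u\|_{L^4_{t,x}}\lesssim E^{1/2}$.
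\item {\it Stability in the energy norm.} Let $U$ be a small solution at frequencies $\lesssim K$. If $u-U$ has energy $\lesssim K^{-1}$ at one time, then this persists, however large $u$ may be in critical norms. This is a scale-invariant relative of Struwe's weak-strong stability theorem \cite{Struwe}. Applied backward from the given sequence of times, it yields Theorem \ref{thm1}.
\item {\it An iteration which decreases the energy of $u-U$.} We show that waves emitted in disjoint time intervals are almost orthogonal, so that on some interval little is emitted. Waves emitted before that interval have dispersed by its end, and can be moved into $U$. The separation of the distant from the recent past, and the pairing of two Duhamel integrals, follow ideas in \cite{CKSTT2,Tao}. Duhamel integrals were also estimated through the energy flux in \cite{KV3}.
\end{itemize}

\subsection*{Outline of the paper}
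Section 2 fixes notation and recalls standard estimates. The interaction Morawetz estimate is proved in Section 3. Sections 4 and 5 contain the proofs of Theorem \ref{thm1} and Theorem \ref{thm2}, respectively.

\section{Preliminaries}

\subsection{Notation and Littlewood--Paley theory}
We write $\Box=\partial_{tt}-\Delta$ and $z=(t,x)$, and abbreviate $L^q_tL^r_x$ to $L^qL^r$. The letters $N,N',K$ denote elements of $2^{\mathbb Z}$. Fix a smooth radial $\varphi$ with values in $[0,1]$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Let $P_{\le N}$ have symbol $\varphi(\xi/N)$, and put $P_N=P_{\le N}-P_{\le N/2}$ and $P_{>N}=1-P_{\le N}$. We write $u_N=P_Nu$, and similarly for the other projections. We set
\begin{align*}
c_N(\vec f)=\|P_N\vec f\|_{\HH^{3/2}},\qquad\|\vec f\|_{\BB_q}=\|c_N(\vec f)\|_{\ell^q}.
\end{align*}
Since $P_N(u_{\le N/16}^3)=0$, we have
\begin{align}\label{telescope}
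P_N(u^3)=\sum_{N'\ge N/8}P_N\Big[u_{N'}\big(u_{\le N'}^2+u_{\le N'}u_{\le N'/2}+u_{\le N'/2}^2\big)\Big].
\end{align}

\subsection{Linear estimates}
Suppose that $\Box u=F+G$ on an interval containing $t_0$. Let $2\le q,r\le\infty$ satisfy $\frac1q+\frac2r\le1$. The Strichartz estimates \cite{KeelTao} and Bernstein's inequality give
\begin{align}\label{str}
\begin{split}
&\sup_tc_N(\vec u(t))+N^{\frac1q+\frac5r-1}\|u_N\|_{L^qL^r}\\
&\hspace{0.6in}\lesssim c_N(\vec u(t_0))+N^{1/2}\|F_N\|_{L^1L^2}+N^{3/2}\|G_N\|_{L^{4/3}_{t,x}}.
\end{split}
\end{align}
We also have $\|S(t)\vec f\|_{L^4_{t,x}}\lesssim\|\vec f\|_{\HH^1}$.

Let $\chi$ be a fixed smooth function supported in $\frac12\le|\xi|\le2$. By stationary phase, the multiplier $\chi(\xi/N)e^{\pm it|\xi|}$ has a convolution kernel which is
\begin{align}\label{kernel}
O\big(N^2|z|^{-2}\omega_N(z)\big),\qquad\textrm{where }\ \omega_N(z)=N\big(1+N\big||t|-|x|\big|\big)^{-2}.
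\end{align}

\subsection{Local theory}
The fractional product rule and the Sobolev embedding give
\begin{align*}
\|u^3\|_{\dot H^{r-1}}\lesssim\|u\|_{L^{10}}^2\|u\|_{\dot H^r},\qquad r\ge1.
\end{align*}
We use the following standard consequences of this bound, the Strichartz estimates and Gronwall's inequality. Data in $\HH^{3/2}$ give rise to a unique maximal solution. On compact intervals it satisfies $u\in L^2L^{10}$ and $u^3\in L^1\dot H^{1/2}$. Additional regularity in $\HH^r$, $r\ge1$, persists. Finally,
\begin{align}\label{criterion}
u\in L^2L^{10}([t_0,T_+)\times\R^5)\quad\Longrightarrow\quad u\textrm{ scatters}.
\end{align}

\section{Bounds of energy-flux and Morawetz type}

The estimates of this section will be applied to differences of solutions, so we allow a forcing term.

\begin{proposition}[Interaction Morawetz estimate]\label{prop_mor}
Let $I$ be an interval containing $t_0$. Suppose that $\vec w\in C(I;\HH^1\cap\HH^{3/2})$, that $w\in L^6_{t,x}$ locally in time, and that $\Box w+w^3=H$. Put
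\begin{align*}
A=E(\vec w(t_0))^{1/2}+\|H\|_{L^1L^2(I\times\R^5)},\qquad\Phi=\mathbf 1_I\,w^2|\nabla_{t,x}w|.
\end{align*}
Then
\begin{align}
\sup_{t\in I}E(\vec w(t))+\sup_{N,\,z'}\int_{I\times\R^5}\omega_N(z-z')w(z)^4\,dz&\lesssim A^2,\label{flux}\\
\|w\|_{L^4_{t,x}(I\times\R^5)}^4+\iint\frac{\Phi(z)\Phi(z')}{|z-z'|^2}\,dz\,dz'&\lesssim A^4.\label{mor}
\end{align}
\end{proposition}

\begin{proof}
We may take $I=[t_1,t_2]$. Mollification and spatial truncation approximate $w$ in energy and in $L^6_{t,x}$, and approximate $\Box w$ in $L^1L^2$. By Fatou's lemma we may therefore assume that $w$ is smooth with compact spatial support.

{\it Step 1: energy and flux.} Since $\frac d{dt}E=\int Hw_t\,dx$, we have $\sup_tE\lesssim A^2$ and $\|Hw_t\|_{L^1_{t,x}}\lesssim A^2$. Integrating the local energy identity over one side of a light cone or of a null hyperplane shows that the energy flux through it is $O(A^2)$. In particular, the integral of $w^4$ over any light cone is $O(A^2)$. Each level set of $|x-x'|-|t-t'|$ is contained in two light cones, and \eqref{flux} follows.

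{\it Step 2: null coordinates.} Write $x=(x_1,y)$ with $y\in\R^4$, and set
\begin{align*}
W(t,\tau,y)=w(t,t-\tau,y),\qquad\widetilde H(t,\tau,y)=H(t,t-\tau,y).
\end{align*}
Thus $W_t$ corresponds to $Lw$, where $L=\partial_t+\partial_{x_1}$, and $W_t+W_\tau$ corresponds to $w_t$. In Steps 2 and 3, the symbols $\nabla$, $\Delta$ and $\langle\cdot,\cdot\rangle$ refer to the variable $y$, and $[f]=f|_{t=t_2}-f|_{t=t_1}$. The equation becomes
\begin{align}\label{nulleq}
W_{tt}+2W_{t\tau}-\Delta W+W^3=\widetilde H.
\end{align}
Define functions of $(\tau,y)$ by
\begin{gather*}
\rho=\int_IW_t^2\,dt,\qquad p=-\int_IW_t\nabla W\,dt,\\
\Theta_{jk}=\int_I\partial_jW\partial_kW\,dt,\qquad\mu_2=\int_IW^2\,dt,\qquad\mu_4=\int_IW^4\,dt.
\end{gather*}
The flux bound on the hyperplanes $t-x_1=\tau$ gives
\begin{align}\label{planeflux}
\sup_\tau\int_{\R^4}\big(\rho+|p|+\operatorname{tr}\Theta\big)\,dy\lesssim A^2.
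\end{align}
Multiplying \eqref{nulleq} by $W_t$ and integrating in $t$, we find
\begin{align}\label{mass}
\partial_\tau\rho+\nabla\cdot p=r_0:=\int_I\widetilde HW_t\,dt-\big[\tfrac12W_t^2+\tfrac12|\nabla W|^2+\tfrac14W^4\big],
\end{align}
and $\|r_0\|_{L^1_{\tau,y}}\lesssim A^2$.

For $\nu>0$ let $\psi(y)=(\nu^2+|y|^2)^{1/2}$. This function is convex, and
\begin{align*}
\Delta\psi=\frac3\psi+\frac{\nu^2}{\psi^3},\qquad-\Delta^2\psi=\frac3{\psi^3}+\frac{6\nu^2}{\psi^5}+\frac{15\nu^4}{\psi^7},\qquad|\nabla\Delta\psi|\lesssim|y|^{-2}.
\end{align*}
From now on $\psi$ and its derivatives are evaluated at $y-y'$, where $y'\in\R^4$ is a parameter. The operator $\Gamma=\nabla\psi\cdot\nabla+\frac12\Delta\psi$ is antisymmetric on $L^2_y$. By Hardy's inequality in $\R^4$, we have $\|\Gamma f\|_{L^2_y}\lesssim\|\nabla f\|_{L^2_y}$ uniformly in $\nu$ and $y'$. Put
\begin{align*}
\mathcal M(\tau,y')=-\int_I\langle W_t,\Gamma W\rangle\,dt=\int p\cdot\nabla\psi\,dy-\frac14\int\Delta\psi\,[W^2]\,dy.
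\end{align*}
By \eqref{planeflux}, $|\mathcal M|\lesssim A^2$. Antisymmetry of $\Gamma$ gives
\begin{align*}
\langle W_{tt}+2W_{t\tau},\Gamma W\rangle=\partial_t\langle W_t+W_\tau,\Gamma W\rangle+\partial_\tau\langle W_t,\Gamma W\rangle.
\end{align*}
We pair \eqref{nulleq} with $\Gamma W$ and integrate by parts. We also differentiate the second expression for $\mathcal M$ in $y'$. With summation over repeated indices, the results are
\begin{align}
\partial_\tau\mathcal M&=\int\Big(\psi_{jk}\Theta_{jk}-\frac14\Delta^2\psi\,\mu_2+\frac14\Delta\psi\,\mu_4\Big)dy+r_1,\label{dM1}\\
\partial_{y'_j}\mathcal M&=-\int\psi_{jk}p_k\,dy+r_{2,j},\label{dM2}
\end{align}
where
\begin{align*}
r_1=\big[\langle W_t+W_\tau,\Gamma W\rangle\big]-\int_I\langle\widetilde H,\Gamma W\rangle\,dt,\qquad r_2=\frac14\int\nabla\Delta\psi\,[W^2]\,dy.
\end{align*}
The Hardy and Cauchy--Schwarz inequalities give $\int\sup_{y'}(|r_1|+|r_2|)\,d\tau\lesssim A^2$.

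{\it Step 3: the interaction identity.} The function $\tau\mapsto\int\rho\mathcal M\,dy'$ has compact support, so its derivative has integral zero. We compute this derivative from \eqref{mass}, \eqref{dM1} and \eqref{dM2}. The terms containing $r_0$, $r_1$ and $r_2$ contribute $O(A^4)$. Hence
\begin{align*}
\iiint\Big\{\psi_{jk}\big(\rho(y')\Theta_{jk}(y)-p_j(y')p_k(y)\big)+\frac{\rho(y')}4\big(\Delta\psi\,\mu_4(y)-\Delta^2\psi\,\mu_2(y)\big)\Big\}dy\,dy'd\tau\lesssim A^4.
\end{align*}
After symmetrization in $y$ and $y'$, the first term in braces becomes $\frac12\int_I\int_I\psi_{jk}\zeta_j\zeta_k\,dt\,dt'$, where
\begin{align*}
\zeta=W_t(t',\tau,y')\nabla W(t,\tau,y)-W_t(t,\tau,y)\nabla W(t',\tau,y').
\end{align*}
It is nonnegative by convexity. Discarding it and letting $\nu\to0$, we obtain
\begin{align}\label{nullmor}
\iiint\rho(\tau,y')\Big(\frac{\mu_2(\tau,y)}{|y-y'|^3}+\frac{\mu_4(\tau,y)}{|y-y'|}\Big)dy\,dy'd\tau\lesssim A^4.
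\end{align}

{\it Step 4: return to space-time.} Let $(n,\alpha)$ be $(1,4)$ or $(2,2)$. Put $g_n=\mathbf 1_I|w|^n|Lw|$ and $h=\int_I|W|^n|W_t|\,dt$. Since $h\le(\mu_{2n}\rho)^{1/2}$, we have $2h(y)h(y')\le\mu_{2n}(y)\rho(y')+\mu_{2n}(y')\rho(y)$. Therefore
\begin{align*}
\iint\frac{g_n(z)g_n(z')}{|z-z'|^\alpha}dz\,dz'&\lesssim\iint_{\R^5\times\R^5}\frac{h(\tau,y)h(\tau',y')}{|(\tau,y)-(\tau',y')|^\alpha}=c\|h\|_{\dot H^{(\alpha-5)/2}(\R^5)}^2\\
&\le c\|h\|_{L^2_\tau\dot H^{(\alpha-5)/2}(\R^4)}^2=c'\iiint\frac{h(\tau,y)h(\tau,y')}{|y-y'|^{\alpha-1}}\lesssim A^4,
\end{align*}
by \eqref{nullmor}. In other words, $\|g_n\|_{\dot H^{-n}(\R^6)}\lesssim A^2$. The same holds for each of the fields $L=\partial_t\pm\partial_{x_j}$, and these span $\R^6$. Since the Riesz kernels are positive, the case $n=2$ gives the bound on $\Phi$ in \eqref{mor}.

Finally, $L(\mathbf 1_Iw^2)=2\cdot\mathbf 1_IwLw+\delta_{t=t_1}w^2-\delta_{t=t_2}w^2$, and
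\begin{align*}
\|\delta_{t=t_i}w^2\|_{\dot H^{-1}(\R^6)}\sim\|w(t_i)^2\|_{\dot H^{-1/2}(\R^5)}\lesssim\|w(t_i)\|_{L^{10/3}}^2\lesssim A^2.
\end{align*}
The case $n=1$ now gives $\|\mathbf 1_Iw^2\|_{L^2(\R^6)}\lesssim\sum_L\|L(\mathbf 1_Iw^2)\|_{\dot H^{-1}(\R^6)}\lesssim A^2$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

\subsection{Small solutions}
We need a small data theory in a Besov norm; see \cite{Planchon} for earlier results of this kind. With all norms taken over $I\times\R^5$, let
\begin{align*}
Z_N(u;I)=N^{1/2}\|u_N\|_{L^2L^5}+N^{7/12}\|u_N\|_{L^3L^4},\qquad\|u\|_{Z(I)}=\sup_NZ_N(u;I).
\end{align*}
Both terms of $Z_N$ are controlled by \eqref{str}. Bernstein's inequality gives $\|u_{\le N}\|_{L^3L^8}\lesssim N^{1/24}\|u\|_Z$. Hence, by \eqref{telescope},
\begin{align}\label{trilinear}
N^{1/2}\|P_N(u^3)\|_{L^1L^2}\lesssim\|u\|_Z^2\sum_{N'\ge N/8}\Big(\frac N{N'}\Big)^{1/2}Z_{N'}(u).
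\end{align}

\begin{lemma}\label{lem_small}
There is $\epsilon_0>0$ such that the following hold.
\begin{enumerate}
\item[(i)] If $u$ is a solution and $\|u\|_{Z([t_0,T_+))}\le\epsilon_0$, then $u$ scatters.
\item[(ii)] Let $t_0\in I$ and $\vec f\in\HH^{3/2}$, and suppose that $v=S(t-t_0)\vec f$ satisfies $\|v\|_{Z(I)}\le\epsilon_0$. Then the solution with $\vec U(t_0)=\vec f$ exists on $I$, and
\begin{align*}
\|U\|_{Z(I)}\le2\|v\|_{Z(I)},\qquad\|U\|_{L^2L^\infty}\lesssim\sum_NN^{1/2}Z_N(v;I).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be a solution on a compact interval $J\ni t_0$. Put $\zeta_N=Z_N(U;J)$ and $\zeta^0_N=Z_N(S(t-t_0)\vec U(t_0);J)$. Since $U^3\in L^1\dot H^{1/2}$, we have $\zeta\in\ell^2$, so $\|\zeta\|_{\ell^\infty}$ depends continuously on $J$. By \eqref{str} and \eqref{trilinear},
\begin{align*}
\zeta\le\zeta^0+C\|\zeta\|_{\ell^\infty}^2\mathcal T\zeta,\qquad(\mathcal T\zeta)_N=\sum_{N'\ge N/8}(N/N')^{1/2}\zeta_{N'}.
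\end{align*}
The positive operator $\mathcal T$ is bounded on $\ell^\infty$, on $\ell^2$, and on $\ell^1$ with the weight $N^{1/2}$. If $\|\zeta\|_{\ell^\infty}\le4\epsilon_0$, iteration of the inequality gives $\|\zeta\|\le2\|\zeta^0\|$ in each of these spaces. In particular,
\begin{align*}
\|U\|_{L^2L^{10}}\lesssim\|\zeta\|_{\ell^2}\lesssim\|\vec U(t_0)\|_{\HH^{3/2}}.
\end{align*}
Now (i) follows from \eqref{criterion}. Part (ii) follows from \eqref{criterion} and a continuity argument, since $\|U_N\|_{L^2L^\infty}\lesssim N^{1/2}\zeta_N$.
\end{proof}

\subsection{Stability of the low frequencies}
The next proposition makes assumptions at one time only.

\begin{proposition}\label{prop_stab}
Let $\epsilon>0$ be smaller than an absolute constant, let $M\ge1$, and let $u$ be a solution on an interval $I\ni t_0$. Suppose that $\sup_Nc_N(\vec u(t_0))\le M$ and that
\begin{align}\label{stabhyp}
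Z_N\big(S(t-t_0)\vec u(t_0);I\big)\le\epsilon^3M^{-2}\quad\textrm{for all }N\le2K.
\end{align}
Put $\lambda=\epsilon^{-3}M^4K^{-1}$. Then $u^3=F+G$ on $I\times\R^5$, where
\begin{align}\label{stabconc}
N^{1/2}\|F_N\|_{L^1L^2}\le\epsilon(1+N\lambda)\ \textrm{ for all }N,\qquad\|G\|_{L^{4/3}_{t,x}}\le\epsilon\lambda^{3/2}.
\end{align}
\end{proposition}

\begin{proof}
Let $U$ be the solution with $\vec U(t_0)=P_{\le K}\vec u(t_0)$. By Lemma \ref{lem_small} it exists on $I$, with $\|U\|_Z\lesssim\epsilon^3$ and $\|U\|_{L^2L^\infty}\lesssim\epsilon^3M^{-2}K^{1/2}$. The difference $w=u-U$ solves
\begin{align}\label{diffeq}
\Box w+w^3=H:=-3Uw^2-3U^2w.
\end{align}
For $r\in\{\frac12,1,\frac54\}$ we have $\|\vec w(t_0)\|_{\HH^r}\lesssim MK^{r-3/2}$. Recalling that $\dot H^{5/4}\subset L^4$, we obtain for small $\epsilon$ that
\begin{align*}
\|U\|_Z\le\epsilon,\quad\|U\|_{L^2L^\infty}\le\epsilon\lambda^{-1/2},\quad E(\vec w(t_0))\le\epsilon^2\lambda,\quad\|\vec w(t_0)\|_{\HH^{1/2}}\le\epsilon\lambda.
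\end{align*}
Locally in time, $u^3$ and $U^3$ are bounded in $L^{5/3}\subset\dot H^{-1/2}$. Hence $\vec w\in C(I;\HH^{1/2}\cap\HH^{3/2})$. Let $J\subset I$ be a compact interval containing $t_0$. With all norms taken over $J\times\R^5$, the quantity
\begin{align*}
D=\lambda^{-1/2}\Big(\sup_{t\in J}E(\vec w(t))^{1/2}+\|w\|_{L^4_{t,x}}\Big)+\lambda^{-1}\sup_NN^{1/2}\|w_N\|_{L^\infty L^2}
\end{align*}
is finite and continuous in $J$, and it is $O(\epsilon)$ when $J=\{t_0\}$.

Fix $N$, and write $f_\lo=P_{\le N/16}f$ and $f_\hi=f-f_\lo$. By Bernstein's inequality,
\begin{gather*}
\|U_\lo\|_{L^2L^\infty}\lesssim\epsilon N^{1/2},\qquad\|U_\hi\|_{L^2L^5}\lesssim\epsilon N^{-1/2},\\
N^{1/2}\|w_\hi\|_{L^\infty L^2}+N^{-1/2}\|w_\lo\|_{L^\infty L^{10/3}}+N^{-3/2}\|w_\lo\|_{L^\infty L^{10}}\lesssim\lambda D.
\end{gather*}
Write $U^2=U_\lo^2+V$, where $V=2U_\lo U_\hi+U_\hi^2$. We have $\|U_\lo U_\hi\|_{L^1L^5}\lesssim\epsilon^2$ and $\|U_\hi^2\|_{L^1L^{5/2}}\lesssim\epsilon^2N^{-1}$. It follows that
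\begin{align*}
\|U_\lo^2w_\hi\|_{L^1L^2}+\|Vw_\lo\|_{L^1L^2}+\|P_N(Vw_\hi)\|_{L^1L^2}&\lesssim\epsilon^2N^{1/2}\lambda D,\\
\|U_\lo w^2\|_{L^1L^2}+\|P_N(U_\hi w^2)\|_{L^1L^2}&\lesssim\epsilon N^{1/2}\lambda D^2.
\end{align*}
In the terms containing $P_N$ we used Bernstein's inequality from $L^{10/7}$ or $L^{10/9}$ to $L^2$. Both $P_N$ and $P_{>N}$ annihilate $U_\lo^2w_\lo$. Therefore
\begin{align}\label{HN}
\|H_N\|_{L^1L^2}\lesssim N^{1/2}\lambda(\epsilon^2D+\epsilon D^2),
\end{align}
and
\begin{align*}
\|P_{>N}H\|_{L^1L^2}\lesssim\|U\|_{L^2L^\infty}\|w\|_{L^4_{t,x}}^2+\|U\|_{L^2L^\infty}^2\|w_\hi\|_{L^\infty L^2}+\|Vw_\lo\|_{L^1L^2}.
\end{align*}
Using the last bound with $N\sim\lambda^{-1}$, and summing \eqref{HN} over the lower frequencies, we get
\begin{align}\label{Hall}
\|H\|_{L^1L^2}\lesssim\lambda^{1/2}(\epsilon^2D+\epsilon D^2).
\end{align}

By Proposition \ref{prop_mor}, the first term of $D$ is $O(\epsilon+\epsilon^2D+\epsilon D^2)$. It dominates the contribution of the frequencies $N\ge\lambda^{-1}$ to the second term. For $N<\lambda^{-1}$, \eqref{str} and \eqref{HN} give
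\begin{align*}
N^{1/2}\|w_N\|_{L^\infty L^2}&\lesssim\|\vec w(t_0)\|_{\HH^{1/2}}+N^{-1/2}\|H_N\|_{L^1L^2}+N^{1/2}\|w\|_{L^4_{t,x}}^3\\
&\lesssim\lambda(\epsilon+\epsilon^2D+\epsilon D^2+D^3).
\end{align*}
Thus $D\lesssim\epsilon+\epsilon^2D+\epsilon D^2+D^3$, and by continuity $D\lesssim\epsilon$ for every $J$. Take $F=U^3-H$ and $G=w^3$. By \eqref{trilinear} and \eqref{Hall}, the bounds \eqref{stabconc} hold with $C\epsilon^3$ in place of $\epsilon$.
\end{proof}

\subsection{Conclusion of the argument}

\begin{proof}[Proof of Theorem \ref{thm1}]
Choose $t_n\uparrow T_+$ and $M\ge1$ such that $\vec u(0)$ and all the $\vec u(t_n)$ have norm at most $M$ in $\BB_q$.

We first apply Proposition \ref{prop_stab} forward in time. Let $\epsilon>0$ be small. Since $c_N(\vec u(0))\to0$ as $N\to0$, hypothesis \eqref{stabhyp} holds with $t_0=0$ and $I=[0,T_+)$ if $K$ is small enough. We insert \eqref{stabconc} into \eqref{str}. This shows that, for each $N$, the limit
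\begin{align}\label{limit}
\vec g_N=\lim_{t\uparrow T_+}P_N\vec S(-t)\vec u(t)
\end{align}
exists in $\HH^{3/2}$. It also shows that $\sup_tc_N(\vec u(t))\lesssim c_N(\vec u(0))+\epsilon$ for $N\le\lambda^{-1}$. As $\epsilon$ is arbitrary,
\begin{align}\label{lowfreq}
\lim_{N\to0}\ \sup_{0\le t<T_+}c_N(\vec u(t))=0.
\end{align}

By Fatou's lemma, the sequence $\|\vec g_N\|_{\HH^{3/2}}$ belongs to $\ell^q$. Since $q<\infty$, it tends to zero as $N\to0$ and as $N\to\infty$. Now fix a small absolute constant $\epsilon$, and put $\eta=\epsilon^3M^{-2}$. There is $t_*\in(0,T_+)$ such that, on $[t_*,T_+)\times\R^5$,
\begin{align*}
N^{1/2}\|S(t)\vec g_N\|_{L^2L^5}+N^{7/12}\|S(t)\vec g_N\|_{L^3L^4}\le\eta/2\quad\textrm{for all }N.
\end{align*}
Indeed, \eqref{str} deals with all but finitely many $N$, and dominated convergence with the rest.

Let $K$ be arbitrary. We use \eqref{lowfreq} for very small $N$, and \eqref{limit} for the finitely many other $N\le2K$. For all large $n$ this gives
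\begin{align*}
Z_N\big(S(t-t_n)\vec u(t_n);[t_*,t_n]\big)\le\eta\quad\textrm{for all }N\le2K.
\end{align*}
We may thus apply Proposition \ref{prop_stab} backward from $t_0=t_n$. Together with \eqref{str}, it gives
\begin{align*}
Z_N(u;[t_*,t_n])\le\eta+C\epsilon\le\epsilon_0\quad\textrm{for all }N\le\epsilon^3M^{-4}K.
\end{align*}
The time $t_*$ does not depend on $n$ or $K$. Letting $n\to\infty$ and then $K\to\infty$, we find that $\|u\|_{Z([t_*,T_+))}\le\epsilon_0$. By Lemma \ref{lem_small}(i), $u$ scatters.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

Throughout this section $\sigma=s-1\in(\frac14,\frac12)$, and constants may depend on $\sigma$. By scaling we take $T=1$. Thus $T_+>1$, and
\begin{align}\label{normalized}
E(\vec u)\le\epsilon^2,\qquad\|S(t)\vec u(0)\|_{L^2L^\infty([1/2,\infty)\times\R^5)}\le\epsilon,\qquad\sup_{0\le t\le1}\|\vec u(t)\|_{\HH^{1+\sigma}}\le\epsilon.
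\end{align}
We will approximate $u$ in energy by solutions which are small in the norm
\begin{align*}
\|v\|_{X(I)}=\sup_N\Big(N^{-1/4}\|v_N\|_{L^2L^\infty}+N^\sigma\|\vec v_N\|_{L^\infty\HH^1}+N^\sigma\|v_N\|_{L^2L^5}\Big).
\end{align*}
These solutions may be large in $\HH^{3/2}$.

\subsection{The approximating solutions}
Suppose that $\|v\|_X\le1$. Then $\|v_N\|_{L^2L^{10}}\lesssim\min\{N^{1/2-\sigma},N^{1/8-\sigma/2}\}$, by Bernstein's inequality and by interpolation. Also $\|v_N\|_{L^4_{t,x}}^2\le\|v_N\|_{L^2L^\infty}\|v_N\|_{L^\infty L^2}$. Summing in $N$, we obtain for general $v$ that
\begin{align}\label{Xembed}
\|v\|_{L^2L^{10}}\lesssim\|v\|_X,\qquad\|v_{>K}\|_{L^4_{t,x}}^4\lesssim K^{-3/2-2\sigma}\|v\|_X^4.
\end{align}
Similarly, $\|v_{\le N}\|_{L^2L^\infty}\lesssim\min\{N^{1/2},N^{1/4}\}\|v\|_X$. We use \eqref{telescope}, with the factor $v_{N'}$ placed in $L^\infty L^2$, to get
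\begin{align}\label{Xcubic}
\|P_N(v^3)\|_{L^1L^2}\lesssim N^{-\sigma}\min\{1,N^{-1/2}\}\|v\|_X^3.
\end{align}
Since $\sigma>\frac14$, it follows from \eqref{str} that Duhamel integrals of $v^3$ are $O(\|v\|_X^3)$ in $X$. In particular, every solution $U$ on $[a,b]$ satisfies
\begin{align}\label{Xduhamel}
\big\|S(t-b)\vec U(b)-S(t-a)\vec U(a)\big\|_{X(\R)}\lesssim\|U\|_{X([a,b])}^3.
\end{align}

\begin{lemma}\label{lem_background}
Let $\delta>0$ be small and let $K\ge1$. Suppose that $\vec f\in\HH^1$ has Fourier support in $|\xi|\le2K$, and that $\|S(t-b)\vec f\|_{X([b,\infty))}\le\delta$. Then the solution with $\vec U(b)=\vec f$ exists on $[b,\infty)$, and on this interval
\begin{align*}
\|U\|_X\le2\delta,\qquad\|U\|_{L^2L^\infty}\le C_0\delta K^{1/4}.
\end{align*}
\end{lemma}

\begin{proof}
The solution lies in $\HH^r$ for all $r\ge1$. Both norms are therefore finite on compact subintervals of its lifespan, and depend continuously on the right endpoint. From $\|U\|_X\le\delta+C\|U\|_X^3$ we get $\|U\|_X\le2\delta$. Global existence then follows from \eqref{Xembed} and \eqref{criterion}.

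For $N\ge4K$ we have $P_N\vec f=0$. Hence \eqref{str} and \eqref{telescope} give
\begin{align*}
\|U_N\|_{L^2L^\infty}\lesssim N\|P_N(U^3)\|_{L^1L^2}\lesssim\delta N^{-\sigma}\|U\|_{L^2L^\infty}^2.
\end{align*}
Thus $\|U\|_{L^2L^\infty}\lesssim\delta K^{1/4}+\delta K^{-\sigma}\|U\|_{L^2L^\infty}^2$. Since $\sigma>\frac14$, a second continuity argument finishes the proof.
\end{proof}

\subsection{Waves emitted in the distant past}

\begin{lemma}\label{lem_far}
Assume \eqref{normalized}. For $\frac12\le a\le1$, $R>0$ and all $N$,
\begin{align*}
\|P_NS(t-a)\vec u(a)\|_{L^2L^\infty([a+R,\infty)\times\R^5)}\lesssim\epsilon+\epsilon^2N^{1/2-\sigma}R^{-1}.
\end{align*}
\end{lemma}

\begin{proof}
Let $u_\lo=P_{\le N/16}u$ and $u_\hi=u-u_\lo$. By the Duhamel formula,
\begin{align*}
P_NS(t-a)\vec u(a)=P_NS(t)\vec u(0)-\int_0^a\frac{\sin((t-t')|\nabla|)}{|\nabla|}P_N(u^3-u_\lo^3)(t')\,dt'.
\end{align*}
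The first term is controlled by \eqref{normalized}. The bound \eqref{flux} holds for $u$ with $A\le\epsilon$. By Minkowski's inequality, its weighted $L^4$ part also holds for $u_\lo$. Using \eqref{kernel} and Cauchy--Schwarz, we bound the second term at a point $z=(t,x)$, $t>a$, by a constant times
\begin{align*}
&N\int_{[0,a]\times\R^5}\frac{\omega_N(z-z')}{(t-t')^2}\big((u^2+u_\lo^2)|u_\hi|\big)(z')\,dz'\\
&\hspace{0.5in}\lesssim\epsilon N^{3/2}\Big(\int_0^a\frac{\|u_\hi(t')\|_{L^2}^2}{(t-t')^4}dt'\Big)^{1/2}\lesssim\epsilon^2N^{1/2-\sigma}(t-a)^{-3/2}.
\end{align*}
It remains to take the $L^2$ norm over $t\ge a+R$.
\end{proof}

\subsection{Almost orthogonality of the emitted waves}
Let $m\ge1$ be an integer, and let $I=[\alpha,\alpha+(2m+1)R]$. We choose two random times in $I$ as follows. For $0\le i\le m$, let $a_i$ be uniformly distributed in $[\alpha+2iR,\alpha+(2i+1)R]$. Let $\iota$ be uniformly distributed in $\{0,\dots,m-1\}$. Take all of these to be independent, and set
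\begin{align}\label{random}
(a,b)=(a_\iota,a_{\iota+1}).
\end{align}
Then $b-a\ge R$. Given $a$, the time $b$ is uniformly distributed in an interval of length $R$.

\begin{lemma}\label{lem_orth}
Suppose that $|I|\le1$, and let $w$, $H$ and $A$ be as in Proposition \ref{prop_mor}. Then, for every $K$,
\begin{align*}
\mathbb E\,\big\|P_{\le K}\big(\vec w(b)-\vec S(b-a)\vec w(a)\big)\big\|_{\HH^1}^2\lesssim m^{-1}\big(A^2+R^{-1}K^{1/2}A^4\big).
\end{align*}
\end{lemma}

\begin{proof}
All norms and inner products of pairs are taken in $\HH^1$. Let
\begin{align*}
\vec d_i=\int_{a_i}^{a_{i+1}}\vec S(-t)\big(0,w^3(t)\big)\,dt,\qquad0\le i<m.
\end{align*}
The increment of $\vec S(-t)\vec w(t)$ over $[a_i,a_{i+1}]$ is $-\vec d_i$ plus a contribution from $H$. The norms of the latter contributions have sum at most $A$. In particular $\|\sum_i\vec d_i\|\lesssim A$, by \eqref{flux}. Moreover,
\begin{align*}
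\sum_i\|P_{\le K}\vec d_i\|^2\lesssim\sum_{N\le K}\sum_i\|P_N\vec d_i\|^2\le\sum_{N\le K}\Big\|P_N\sum_i\vec d_i\Big\|^2+\sum_{N\le K}\sum_{i\ne j}|\langle P_N\vec d_i,P_N\vec d_j\rangle|.
\end{align*}
The first sum on the right is $O(A^2)$. It therefore suffices to prove that
\begin{align}\label{cross}
\mathbb E\sum_{i\ne j}|\langle P_N\vec d_i,P_N\vec d_j\rangle|\lesssim R^{-1}N^{1/2}A^4.
\end{align}

We have
\begin{align*}
\langle P_N\vec d_i,P_N\vec d_j\rangle=\int_{a_i}^{a_{i+1}}\!\!\int_{a_j}^{a_{j+1}}\Big\langle\nabla(w^3)(t),\frac{\cos((t-t')|\nabla|)}{|\nabla|^2}P_N^2\nabla(w^3)(t')\Big\rangle_{L^2}dt'dt.
\end{align*}
By \eqref{kernel}, the operator appearing here has kernel $O(|z-z'|^{-2}\omega_N(z-z'))$. Two given times $t,t'$ are separated by one of the $a_i$ with probability at most $|t-t'|/R$. Since $\omega_N\le N$, we also have $|z|^{-1}\omega_N(z)\le N^{1/2}(|z|^{-2}+\omega_N(z))$. The left side of \eqref{cross} is thus at most a constant times
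\begin{align*}
\frac{N^{1/2}}R\iint\Big(\frac1{|z-z'|^2}+\omega_N(z-z')\Big)\Phi(z)\Phi(z')\,dz\,dz'.
\end{align*}
The first part of this integral is $O(A^4)$ by \eqref{mor}. For the second part, we use
\begin{align*}
2\Phi(z)\Phi(z')\le w(z)^4|\nabla_{t,x}w(z')|^2+w(z')^4|\nabla_{t,x}w(z)|^2.
\end{align*}
By \eqref{flux}, that part is $O(A^2\cdot|I|A^2)$. This proves \eqref{cross}.
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem \ref{thm2}]
We will choose a large integer $m$, depending on $\sigma$, and then a small $\epsilon$, depending on $\sigma$ and $m$. Implicit constants are independent of $m$, $\epsilon$ and the index $k$ below. Put
\begin{align*}
\delta=\epsilon^{2/3},\qquad R_k=\frac1{4(2m+1)(k+1)^2}.
\end{align*}
We construct times $b_k$ with $b_0=\frac12$ and $R_k\le b_{k+1}-b_k\le(2m+1)R_k$. Since $\sum_k(2m+1)R_k<\frac12$, all times used in the construction lie in $[\frac12,1]$. We also construct finite energy solutions $U^k$ on $[b_k,\infty)$ such that, with $w^k=u-U^k$,
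\begin{align}\label{induction}
\|U^k\|_X\le2\delta,\qquad\|U^k\|_{L^2L^\infty}\le C_0\delta2^{k/4},\qquad E(\vec w^{\,k}(b_k))\le2\epsilon^22^{-2\sigma k}.
\end{align}
For $k=0$ we take $U^0=0$. Suppose that the construction has been carried out up to the index $k$.

{\it Step 1: stability.} The function $w^k$ solves \eqref{diffeq}, with a forcing term $H^k$. For $b_k<\beta<T_+$ let
\begin{align*}
A_k(\beta)=E(\vec w^{\,k}(b_k))^{1/2}+\|H^k\|_{L^1L^2([b_k,\beta]\times\R^5)}.
\end{align*}
By Proposition \ref{prop_mor} and \eqref{Xembed},
\begin{align*}
\|H^k\|_{L^1L^2}&\lesssim\|U^k\|_{L^2L^\infty}\|w^k\|_{L^4_{t,x}}^2+\|U^k\|_{L^2L^{10}}^2\|w^k\|_{L^\infty L^{10/3}}\\
&\lesssim\delta2^{k/4}A_k(\beta)^2+\delta^2A_k(\beta).
\end{align*}
Since $\sigma>\frac14$, a continuity argument in $\beta$ gives
\begin{align}\label{Ak}
\sup_{b_k\le t<T_+}\|\vec w^{\,k}(t)\|_{\HH^1}\lesssim\sup_\beta A_k(\beta)\lesssim\epsilon2^{-\sigma k}.
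\end{align}
The same bound holds for the earlier indices.

{\it Step 2: choice of the new data.} Let $K=2^{k+1}$. Choose $(a,b)$ as in \eqref{random}, with $\alpha=b_k$ and $R=R_k$, and set
\begin{align*}
\vec f=P_{\le K}\big(\vec U^k(b)+\vec S(b-a)\vec w^{\,k}(a)\big).
\end{align*}
Then
\begin{align*}
\vec u(b)-\vec f=P_{>K}\vec u(b)+P_{\le K}\big(\vec w^{\,k}(b)-\vec S(b-a)\vec w^{\,k}(a)\big).
\end{align*}
By \eqref{normalized}, the first term has $\HH^1$ norm at most $\epsilon K^{-\sigma}$. The second is estimated by Lemma \ref{lem_orth} and \eqref{Ak}.

For the potential energy, we write the first component of $\vec u(b)-\vec f$ as
\begin{align*}
P_{>K}U^k(b)+w^k(b)-P_{\le K}S(b-a)\vec w^{\,k}(a).
\end{align*}
We average in $b$ with $a$ fixed. The three terms are controlled, in order, by \eqref{Xembed}, by \eqref{mor}, and by the linear $L^4_{t,x}$ estimate. The fourth power of the $L^4_x$ norm therefore has expectation
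\begin{align*}
O\big(R_k^{-1}(\delta^4K^{-3/2-2\sigma}+\epsilon^4K^{-4\sigma})\big).
\end{align*}
Altogether,
\begin{align*}
\mathbb E\,E(\vec u(b)-\vec f)\le\epsilon^2K^{-2\sigma}\Big(1+\frac Cm+Cm(k+1)^2\big(\epsilon^2K^{1/2-2\sigma}+\epsilon^{2/3}K^{-3/2}\big)\Big).
\end{align*}
Because $\sigma>\frac14$, the sequence $(k+1)^2K^{1/2-2\sigma}$ is bounded. For large $m$ and then small $\epsilon$, the right side is at most $2\epsilon^2K^{-2\sigma}$ for all $k$. We fix $(a,b)$ with $E(\vec u(b)-\vec f)\le2\epsilon^2K^{-2\sigma}$, and put $b_{k+1}=b$.

{\it Step 3: the free evolution of the new data is small.} Let $v=S(t-a)\vec u(a)$. Then
\begin{align*}
S(t-b)\vec f=P_{\le K}\big(v+S(t-b)\vec U^k(b)-S(t-a)\vec U^k(a)\big).
\end{align*}
By \eqref{Xduhamel}, $\|S(t-b)\vec f\|_{X([b,\infty))}\lesssim\|v\|_{X([b,\infty))}+\delta^3$. By \eqref{normalized} and \eqref{str}, the last two terms in the definition of $\|v\|_X$ are $O(\epsilon)$. So is the first term when $N\le1$. For $N=2^n$ with $n\ge1$, we claim that
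\begin{align}\label{vN}
\|v_N\|_{L^2L^\infty([b,\infty)\times\R^5)}\lesssim\epsilon+\epsilon^2mn^2N^{1/2-\sigma}+\delta^3N^{1/4}.
\end{align}
If $4n>k$, this follows from Lemma \ref{lem_far} with $R=R_k$. If $j:=4n\le k$, we write
\begin{align*}
v=S(t-b_j)\vec u(b_j)&+\big(S(t-a)\vec U^j(a)-S(t-b_j)\vec U^j(b_j)\big)\\
&+\big(S(t-a)\vec w^{\,j}(a)-S(t-b_j)\vec w^{\,j}(b_j)\big).
\end{align*}
Since $b\ge b_j+R_j$, Lemma \ref{lem_far} applies to the first term with $R=R_j$. The second term is $O(\delta^3)$ in $X$, by \eqref{Xduhamel}. By \eqref{str} and \eqref{Ak}, the third term contributes at most a constant times $N\epsilon2^{-\sigma j}=\epsilon N^{1-4\sigma}\le\epsilon$. This proves \eqref{vN}.

As $n^2N^{1/2-\sigma}\lesssim N^{1/4}$, we conclude that
\begin{align*}
\|S(t-b)\vec f\|_{X([b,\infty))}\le C(\epsilon+m\epsilon^2+\delta^3)\le\delta
\end{align*}
for small $\epsilon$. Let $U^{k+1}$ be the solution given by Lemma \ref{lem_background}. It satisfies \eqref{induction}, and the induction is complete.

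{\it Step 4: conclusion.} By \eqref{Ak}, $U^k\to u$ in $L^\infty([1,T_+);L^{10/3})$. By \eqref{Xembed}, the $U^k$ are bounded in $L^2L^{10}([1,\infty)\times\R^5)$. Fatou's lemma gives $u\in L^2L^{10}([1,T_+)\times\R^5)$, and $u$ scatters by \eqref{criterion}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A free wave with Schwartz data is $O(t^{-2})$ in $L^\infty_x$. Hence \eqref{hyp_data} holds for all $T\ge T_0$, with $T_0$ as in the statement. Since $u$ does not scatter, \eqref{hyp_s} fails for every $T\in[T_0,T_+)$. This proves (i).

For (ii), let $\frac14<\sigma'<\min\{s-1,\frac12\}$, and apply the same observation with the exponent $1+\sigma'$. Interpolation with the conserved energy gives, for large $T$,
\begin{align*}
T^{1/2-\sigma'}\lesssim\sup_{0\le t\le T}\|\vec u(t)\|_{\HH^{1+\sigma'}}\lesssim_u\sup_{0\le t\le T}\|\vec u(t)\|_{\HH^s}^{\sigma'/(s-1)}.
\end{align*}
As $\sigma'\downarrow\frac14$, the exponent $(s-1)(\frac12-\sigma')/\sigma'$ tends to $s-1$, and (ii) follows.
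\end{proof}

\end{document}
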